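# Irreducibility and algebraic independence for the first and second Painlevé hierarchies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joshi and Mazzocco conjectured that every equation of the second Painlevé hierarchy is irreducible for generic values of its parameter $\alpha$. We prove that these equations are strongly minimal exactly when $\alpha\notin\frac12+\mathbb Z$, and that every equation of the first hierarchy is strongly minimal. Within each hierarchy, we determine all algebraic relations among solutions of these strongly minimal equations.

## 1. Results

The Lenard polynomials are defined by
$$L_0=\tfrac12,\qquad L_{j+1}'=(\partial^3+4u\partial+2u')L_j,\qquad L_{j+1}[0]=0 .$$
Thus $L_1=u$ and $L_2=u''+3u^2$, and the coefficient of $u^j$ in $L_j$ is positive. For $n\ge1$ and complex constants $t_j,\alpha$, the equations of order $2n$ in the two hierarchies are
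$$\sum_{j=1}^{n+1}t_jL_j[w]=x,\qquad t_{n+1}=1,\ t_n=0,\tag{I}$$
$$(\partial+2w)\sum_{j=1}^{n}t_jL_j[w'-w^2]=xw+\alpha,\qquad t_n=1.\tag{II}$$
An equation is *admissible* if it is (I), or (II) with $\alpha\notin\frac12+\mathbb Z$.

With $F=\sum t_jL_j[w'-w^2]-x/2$, equation (II) reads $F'+2wF=\alpha-\frac12$. Its *classical Bäcklund transformations* [CJP] are generated by
$$(w,\alpha)\mapsto(-w,-\alpha),\qquad (w,\alpha)\mapsto\Big(w-\frac{\alpha-1/2}{F},\,1-\alpha\Big).$$

**Theorem A.** *Every admissible equation is strongly minimal. That is, for every differential field $K\supseteq\mathbb C(x)$ and every solution $w$ in an extension of $K$,*
$$\operatorname{trdeg}_K K(w,w',w'',\dots)\in\{0,2n\}.$$

**Theorem B.** *Let $w_1,\dots,w_m$ be non-rational solutions of admissible equations from the same hierarchy, of orders $2n_1,\dots,2n_m$. Suppose the functions $w_i^{(j)}$, $0\le j<2n_i$, are algebraically dependent over $\mathbb C(x)$. Then for some $i\ne i'$ the two equations have the same $n$ and the same $t_j$, and:*

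- *in case (I), $w_i=w_{i'}$;*
- *in case (II), $w_{i'}$ is a classical Bäcklund transform of $w_i$.*

The condition on $\alpha$ in Theorem A is sharp. For $\alpha=\frac12$, every solution of the equation $F=0$, of order $2n-1$, solves (II). Bäcklund transformations carry these solutions to the other half-integers.

Theorem A implies irreducibility in Umemura's sense by the standard argument ([U], [NP1, Appendix]). No non-rational solution lies in a tower over $\mathbb C(x)$ whose steps are strongly normal, for instance Picard–Vessiot, or have transcendence degree less than $2n$. This proves the irreducibility conjecture of [JM]. For admissible $\alpha$ it applies in particular to the non-rational tritronquée solutions studied there.

**Previous results.** For $n=1$, Theorem A is due to Nishioka [Ni1], Umemura [U], Noumi–Okamoto [NO] and Umemura–Watanabe [UW]. For $n_i=1$, Theorem B is due to Nishioka [Ni2] in case (I). In case (II) it was recently completed by Eagles and Nagloo [EN], following [NP2, Na, FN]. They also treat half-integer $\alpha$, which we do not.

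For $n\ge2$, Domrin, Shumkin and Suleimanov proved the other conjecture of [JM]: *all solutions of (I) and (II) are meromorphic on $\mathbb C$* [DSS, §III]. We use this theorem. Weaker transcendence and non-integrability results are in [Ku, Sh, CG]. I know of no earlier proof of either theorem for any equation with $n\ge2$.

**Method.** Algebraic relations among solutions define an invariant variety $Z$, of dimension $d+1$. Rescaling degenerates $Z$ to a subvariety of an integrable system, fibred over a cone $S$ of spectral curves. A cohomological argument shows that the fibres have dimension at most $d/2$. Positivity of the Hodge bundle gives the opposite bound. Equality determines $S$, and averaging near a cuspidal curve excludes the remaining proper subvarieties.

The rescaling is Boutroux's, and the resulting family is modelled on the Deligne–Simpson degeneration of connections to Higgs fields. The averaging uses Krichever's real-normalized differentials [GK]. The link between action and tau function is inspired by [IP], and the first step of Proposition 15 follows an idea of [Ni2, Na].

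"Very general" means outside countably many proper subvarieties.

## 2. The equations and their autonomous limit

Until §8, fix $m$ admissible equations from one hierarchy, with the same $n$. They define a polynomial vector field $D$ on $M=\mathbb C\times(\mathbb C^{2n})^m$, with coordinates $x,w_i^{(j)}$ and $Dx=1$. A subvariety is *invariant* if $D$ is tangent to it. We write $M_i$ for the space of the $i$-th equation, and drop $i$ when discussing one factor.

Put $\nu=0$, $u=w$ in case (I), and $\nu=1$, $u=w'-w^2$ in case (II). Let $\kappa=2n+3-2\nu$. Give $w^{(j)}$ weight $j+2-\nu$ and $x$ weight $\kappa-1$.

Transport $D$ by the weighted scaling $z\mapsto s\cdot z$ and multiply it by $s$. This gives a vector field $D_s$, polynomial in $s$, with
$$D_1=D,\qquad D_sx=\varepsilon:=s^\kappa .$$
For $D_0$, the coordinate $x$ is constant, and $\alpha$ and the lower $t_j$ disappear. The time variable of $D_s$ is called $\xi$.

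### Spectral curves

Let $\lambda$ have weight 2. With the $t_j$ rescaled as in $D_s$, set
$$U=\frac{2}{4^{n}}\Big(\sum_jt_j\sum_{l=0}^{j+\nu-1}(4\lambda)^{j+\nu-1-l}L_l[u]-\frac{\nu x}2\Big),$$
$$V=\tfrac12U',\qquad W=(\lambda-u)U-V',\qquad R=V^2+UW .$$
The polynomial $U$ is monic of degree $n$. The Lenard recursion gives
$$R'=c_0\varepsilon\lambda^\nu U,\qquad c_0=-2^\nu4^{-n}.$$
In case (II) this uses $\partial^3+4u\partial+2u'=(\partial-2w)\partial(\partial+2w)$. Let $h$ be the part of $\lambda^{-\nu}R$ in degrees $0,\dots,n$. Then
$$h'=c_0\varepsilon U.\tag{1}$$

At $s=0$ we have the standard Mumford system
$$U'=2V,\qquad V'=(\lambda-u)U-W,\qquad W'=-2(\lambda-u)V,\tag{2}$$
with $R=\lambda^{2n+1}+\lambda^\nu h$ and $h=c_0x\lambda^n+\cdots$. Let $\mathcal B$ be the space of tuples $h=(h_1,\dots,h_m)$ of this form, with a common $x$. A *cone* is an irreducible closed subvariety of $\mathcal B$ stable under scaling.

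In case (II), at $s=0$, put $H=(V+wU)/\lambda$ and $\tilde U=U-H'$. These are polynomials, and
$$R=\lambda(\lambda H^2+U\tilde U),\qquad U'=2\lambda H-2wU,\qquad \tilde U'=-2\lambda H+2w\tilde U.\tag{3}$$
These relations are symmetric under $(w,U,\tilde U,H)\mapsto(-w,\tilde U,U,-H)$. So $\tilde U$ belongs to a second solution of (2), with the same $R$ and potential $\tilde u=-w'-w^2$.

Write $R=Q^2P$, with $P$ monic and squarefree of degree $2k+1$. Let $C$ be the genus $k$ curve $y^2=P$. Define $v\in\operatorname{Lie}\operatorname{Jac}C$ as the functional sending $p\,d\lambda/y$ to the coefficient of $\lambda^{k-1}$ in $p$. The same definition applies to generalized Jacobians of singular curves of this form.

For $h\in\mathcal B$, let $A(h)\subseteq\prod\operatorname{Jac}C_i$ be the smallest abelian subvariety tangent to $(v_1,\dots,v_m)$. Put $b(h)=\dim A(h)$. For a cone $S$, let $b(S)$ be its very general value.

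We use the linearization theorem of Mumford and Beauville; see [IVY, §2]. Along a solution of (2), $\Gamma=\gcd(U,V,W)$ is constant. The triples with given $R$ and $\Gamma$ form an open subset of the generalized Jacobian of $y^2=R/\Gamma^2$, and the flow is translation along $v$, up to a universal factor. The last assertion extends from smooth to singular curves by continuity, since Beauville's isomorphism holds in families. Consequently:

> $(\ast)$ The Zariski closure of a $D_0$-orbit over $h$ has dimension at least $\dim G\ge b(h)$. Here $G$ is the Zariski closure of $\exp(\mathbb Cv)$ in the product of these generalized Jacobians.

### Poles and the action

**Lemma 1.** *For every $s$, all solutions of $D_s$ are meromorphic on $\mathbb C$. At a pole $\xi_0$,*
$$\text{(I)}\quad w=-\frac{r(r+1)}{(\xi-\xi_0)^2}+O(1),\ \ r\in\mathbb Z_{>0};\qquad \text{(II)}\quad w=\frac r{\xi-\xi_0}+O(\xi-\xi_0),\ \ r\in\mathbb Z\setminus\{0\}.$$

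*Proof.* Meromorphy follows from [DSS] if $s\ne0$. For $s=0$, linearization shows that $u$ and $\tilde u$ are meromorphic. In case (II), so are $w'$ and $w^2$, and hence $w$.

Comparing pole orders in the equation gives order 2 in case (I) and order 1 in case (II). If $u=-a\xi^{-2}+\cdots$ and $L_j=l_j\xi^{-2j}+\cdots$, then
$$l_{j+1}=\frac{2(2j+1)}{j+1}\big(j(j+1)-a\big)l_j .$$
In case (I) the equation requires $l_{n+1}=0$. In case (II) it requires $(r-n)l_n=0$, with $a=r(r+1)$. This gives the leading coefficients.

Finally, $u$ has no residues. This follows from (1) for $s\neq0$, and from continuity of contour integrals for $s=0$. ∎

Since $\delta L_{j+1}/\delta u=(4j+2)L_j$, our equations are the Euler–Lagrange equations of
$$\mathcal L=\sum_j\frac{t_jL_{j+1}[u]}{4j+2}+\begin{cases}-xw&\text{(I)},\\ xw^2/2+\alpha w&\text{(II)}.\end{cases}$$
Let $\vartheta$ be the Poincaré–Cartan form of $\mathcal L$, restricted to the equation, and put $\Omega=d\vartheta$. These forms are polynomial, with $\vartheta(D)=\mathcal L$ and $\iota_D\Omega=0$. Modulo $dx$, the form $\Omega$ has weight at most $\kappa$.

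**Lemma 2.** *At a pole of a solution, $\mathcal L\,dx$ has residue $r(r+1)$ in case (I), and $r^2/2+\alpha r$ in case (II).*

*Proof.* By (1), $L_1,\dots,L_n$ have no residues. The integral of $\mathcal L\,dx$ around the pole is stationary under the variation $w(x)\mapsto s^{2-\nu}w(sx)$ at $s=1$. This gives $\sum t_j\operatorname{Res}L_{j+1}=0$, so the top Lenard term has no residue either. The remaining terms are computed from Lemma 1. ∎

## 3. The space of solutions

Let $X$ be the set of pairs $(s,\gamma)$, with $\gamma$ a meromorphic solution of $D_s$. Let $X^a$ be the subset where $\gamma$ is regular at $\xi=a$. Evaluation at $a$ identifies $X^a$ with $\mathbb C\times M$.

The transition maps are holomorphic, by continuation along paths avoiding the poles. Any two points lie in a common chart with $a\in\mathbb Q$. So $X$ is a complex manifold, and translation in $\xi$ is a complete holomorphic flow $\varphi_\xi$. We write $X_s$ for the fibre over $s$.

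**Lemma 3.** *For each compact $\mathfrak b\subset\mathcal B$, there is a compact subset of $M$ which every $D_0$-solution over $\mathfrak b$ meets within a uniformly bounded complex time. In particular, $h:X_0\to\mathcal B$ is proper.*

*Proof.* Over $h=0$ the generalized Jacobians are vector groups. So $u$, $\tilde u$, and hence $w$, are rational in $\xi$. They tend to zero at infinity, since otherwise the highest power of $w$ would dominate the equation.

Use weighted homogeneous norms on $M$ and $\mathcal B$. Compactness of $\{|z|=1,\ h(z)=0\}$ and scaling give constants $C,T$ with the following property. If $|z|>C|h(z)|$, the flow takes $z$ to a point of norm at most $|z|/2$, in a time of modulus at most $T/|z|$. Iterating, any $z\in M$ reaches norm at most $\max(1,C|h(z)|)$ in total time at most $2T$. ∎

Patch the functions $\gamma\mapsto h(\gamma(a))$ by a partition of unity. This gives a smooth map $\tilde h:X\to\mathcal B$ extending $h|_{X_0}$. By (1), the additive cocycle
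$$c(\xi,\gamma)=\frac{\tilde h(\varphi_\xi\gamma)-\tilde h(\gamma)}{c_0\varepsilon}$$
extends continuously to $s=0$. If both endpoints lie in $X^0$, it equals $\int_0^\xi U\,d\xi+g(\varphi_\xi\gamma)-g(\gamma)$, where $g$ is continuous on $X^0$.

Given a closed ball $\mathfrak b\subset\mathcal B$, choose a compact neighbourhood $\mathcal K\subset X$ of $h^{-1}(\mathfrak b)\subset X_0$. For small $s_0$, the set $\{\gamma\in\mathcal K:\tilde h\in\mathfrak b,\ |s|\le s_0\}$ misses $\partial\mathcal K$. We call it a *tube*. An orbit can leave a tube only through $\tilde h^{-1}(\partial\mathfrak b)$.

Put $q=w_i$ in case (I) and $q=-w_i^2$ in case (II). On $X^a$, solve
$$(\log\tau)''=q,\qquad \tau(a)=1,\qquad\tau'(a)=0.$$
By Lemma 1, $\tau$ is entire, with zeros of order $r(r+1)$, respectively $r^2$. By Cauchy's formula it is holomorphic in $\gamma$. The local equations $\tau(0)=0$ define an effective divisor $\Theta_i$ on $X$.

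In case (II), the functions $\exp\int_a^0w_i$ are meromorphic, since their products with $\tau(0)$ are holomorphic. They define a divisor $\Delta_i$. In case (I) put $\Delta_i=0$. Let $\theta_i,\delta_i$ be the cohomology classes of these divisors, and $\theta=\sum\theta_i$.

For every compact irreducible analytic set $\Phi\subset X$ of dimension $\ell$,
$$\theta^\ell\cdot\Phi>0.\tag{4}$$
Indeed, $\theta$ is represented by an effective divisor with support $X\setminus X^a$, for any $a$. Choose $a$ so that $\Phi$ meets $X^a$. If $\ell>0$, then $\Phi$ is not contained in the affine space $X^a$, and (4) follows by induction.

**Lemma 4.** *The form $\Omega_i$ extends holomorphically to $X_1$. Up to a universal sign, its class is $2\pi\sqrt{-1}\,\theta_i$ in case (I), and $2\pi\sqrt{-1}(\theta_i/2+\alpha_i\delta_i)$ in case (II). Moreover, $\theta_i|_{X_1}$ is represented by a closed holomorphic 2-form annihilated by $D$.*

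*Proof.* We may take $m=1$. The form $\Omega$ extends because it is invariant under the flow. It equals $d\vartheta$ off $\Theta$, so its class is a combination of the components of $\Theta$. Each coefficient is $\int\Omega-\oint\vartheta$ on a small transverse disc. Choose the disc inside an orbit, where $\Omega$ vanishes. Lemma 2 then gives the stated class.

It remains to represent $\delta$ in case (II). The flow gives $X_1\cong\mathbb C\times Y$, where $Y$ is the manifold of solutions $w(x)$. It suffices to construct a holomorphic connection on $\mathcal O(\Delta)|_Y$ and pull back its curvature. The fibre of this bundle is the line spanned by $\exp(-\int w)$.

Consider the compatible Lax pair
$$\psi''=(\lambda-u)\psi,\qquad \partial_\lambda\binom{\psi}{\psi'}=\frac1{c_0\lambda}\begin{pmatrix}-V&U\\ W&V\end{pmatrix}\binom{\psi}{\psi'}.$$
At $\lambda=\infty$, the second equation has exponential factors of order $n+\frac12$. There are $2n+1$ sectors per turn, each with a line $E_j$ of recessive solutions. These lines depend holomorphically on parameters, and consecutive lines are distinct [Si].

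Transport in $x$ grows at most like $\exp(C|\lambda|^{1/2})$, so it preserves each $E_j$. The monodromy around a pole of $w$ is unipotent, because the exponents there are integers. It preserves two distinct lines, so it is trivial. The joint solutions therefore form a rank two holomorphic bundle $E$ on $Y$, with trivial determinant.

From $E=E_j\oplus E_{j+1}$ we get $E_{j+1}\cong E_j^{-1}$. Monodromy in $\lambda$ gives $E_{j+2n+1}\cong E_j$. Hence each $E_j^{2}$ is trivial, and $E$ has a holomorphic connection.

At $\lambda=0$ the residue has eigenvalues $\pm\frac12(\alpha-\frac12)$ and has $(1,-w)$ as an eigenvector. The difference of the eigenvalues is not an integer, by admissibility. So the Frobenius solutions exhibit $\mathcal O(\Delta)$ as a direct summand of $E$, and it inherits a connection. ∎

## 4. Cones of spectral curves

Let $\mathcal P_N$ be the space of polynomials $f=\lambda^N+O(\lambda^{\lfloor N/2\rfloor})$. Each spectral polynomial has one of the forms
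$$R=\lambda^jf,\qquad f\in\mathcal P_N,\qquad (j,N)=(0,2n+1),\ (1,2n),\ (2,2n-1).\tag{5}$$
The first is case (I). The others are case (II), with $h(0)\ne0$ and $h(0)=0$ respectively.

Let $\Sigma(N,k)$ be the space of monic pairs $(Q,P)$ with $Q^2P\in\mathcal P_N$ and $\deg Q=\lfloor N/2\rfloor-k$. Here $P$ need not be squarefree. The *vertex* is the pair with $Q^2P=\lambda^N$.

**Lemma 5.** *Away from the vertex, $QP$ has at least $\deg(QP)-k$ distinct nonzero roots. For $k\ge1$, the space $\Sigma(N,k)$ is irreducible of dimension $k+1$.*

*Proof.* Let $f=Q^2P\neq\lambda^N$. The polynomial $Nf-\lambda f_\lambda$ is nonzero, has degree at most $\lfloor N/2\rfloor$, and is divisible by $\gcd(f,\lambda f_\lambda)$. So $f$ has at least $\lceil N/2\rceil=\deg(QP)-k$ distinct nonzero roots. In particular $e=\deg\gcd(Q,P)\le k$.

Counting equations shows that every component of $\Sigma(N,k)$ has dimension at least $k+1$. The tangent space is given by $\deg(2P\dot Q+Q\dot P)\le k$. The map $(\dot Q,\dot P)\mapsto2P\dot Q+Q\dot P$ has kernel of dimension $e$. Its image consists of the multiples of $\gcd(Q,P)$ of degree less than $\deg QP$. So the tangent space has dimension $e+(k+1-e)$.

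Thus $\Sigma(N,k)$ is a complete intersection of dimension at least 2, smooth away from the vertex. It is therefore normal. Being connected, it is irreducible. ∎

The condition $b(h)=0$ means that every $C_i$ has genus zero.

**Lemma 6.** *The locus $b=0$ in $\mathcal B$ has dimension one. At each of its nonzero points, $x\ne0$ and every $R_i$ has the form $(\lambda-e)\prod_{j=1}^n(\lambda-a_j)^2$, with $e,a_1,\dots,a_n$ distinct. No two of the numbers $\omega_j=\sqrt{a_j-e}$ belonging to one $R_i$ have a rational ratio.*

*Proof.* In genus zero, $f$ in (5) comes from $\Sigma(N,0)$. Away from the vertex, $QP$ has simple nonzero roots, and $Nf-\lambda f_\lambda$ is a nonzero constant times $Q$. Hence $x\neq0$.

If $N=2n$, this forces $Q=\lambda^n+\text{const}$, and $e=0$. The ratios of distinct $a_j$ are roots of unity different from 1, so they are not rational squares.

If $N=2g+1$, scale so that $e=1$. Then
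$$Q=\sum_{l=0}^g\binom{2l}{l}4^{-l}\lambda^{g-l}.$$
Only the assertion about ratios remains to be proved. Let $\operatorname{ord}$ be a 2-adic valuation with $\operatorname{ord}2=1$. The numbers $\binom{2l}l$ are even for $l\geq1$, and their valuations increase by at most 1 at each step. So every root $a$ of $Q$ has $0<\operatorname{ord}(4a)\le1$. Therefore $z=a-1$ satisfies
$$-2<\operatorname{ord}z\le-1 .$$
The additional double root $a=0$ in the third form of (5) has $z=-1$. Its ratio with any other $z$ has a valuation that is not an even integer, so it is not a rational square.

Suppose that $z$ and $z(1+t_0)$ are distinct roots of $q(z)=Q(1+z)$, with $1+t_0$ a rational square. This square is a 2-adic unit, so $\operatorname{ord}t_0\ge3$. The polynomial $q$ satisfies
$$2z(1+z)q_z+(1-2gz)q=\text{const}\ne0 .$$
Put $\zeta=z/(1+z)$, which is a unit, and
$$G(t)=q(z(1+t))\,(1+t)^{1/2}(1+\zeta t)^{-g-1/2}.$$
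Then $G(0)=G(t_0)=0$, and
$$G_t=c\,(1+t)^{-1/2}(1+\zeta t)^{-g-3/2}=c\Big(1+\sum_{l\ge1}g_lt^l\Big),$$
with $c\neq0$ and $\operatorname{ord}g_l\ge1-2l$. Hence
$$G(t_0)=ct_0\Big(1+\sum_{l\geq1}\frac{g_lt_0^l}{l+1}\Big).$$
The sum converges and all its terms have positive valuation. So $G(t_0)\neq0$, a contradiction. ∎

**Lemma 7.** *Every cone satisfies $\dim S\le b(S)+1$. If equality holds, $S$ contains a nonzero point with $b=0$.*

*Proof.* By Lemma 6 and induction, it suffices to show that a cone of dimension at least 2 contains a cone of codimension one with smaller $b$. Suppose it does not, and put $b=b(S)\ge1$.

Order the roots of the $R_i$ and projectivize. In the resulting variety take a very general complete intersection curve. Roots that are generically distinct collide on it only at very general points of divisors. At these collision points $b(h)\ge b$, by assumption.

Pass to a smooth finite cover $T$ of this curve. The roots become sections of $\mathsf L^2$, for a line bundle $\mathsf L$ of positive degree. Write $R_i=Q_i^2P_i$, with $P_i$ generically squarefree of degree $2k_i+1$. The equation $y^2=P_i$, completed by a section at infinity, defines a normal surface $\mathcal C_i^\flat\to T$. After a further cover, it has a regular semistable resolution $\mathcal C_i\to\mathcal C_i^\flat$.

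Let $\mathcal A$ be the identity component of the Néron model of the generic $A(h)$; see [BLR]. The map $\mathcal A\to\prod\operatorname{Pic}^0(\mathcal C_i/T)$ has a left inverse up to isogeny. So $\operatorname{Lie}\mathcal A$ is a subbundle, and it contains $v$ at every point.

At a collision point $t$, the abelian part of $\prod\operatorname{Pic}^0(\mathcal C_{i,t})$ is
$$\prod_i\operatorname{Jac}C_i(h(t))\times\prod\operatorname{Jac}(\text{exceptional curves}).$$
The vector $v$ maps to $(v(h(t)),0)$. The image of $\mathcal A_t$ thus contains $A(h(t))\times0$, which has dimension at least $b$. Hence $\mathcal A_t$ is isogenous to $A(h(t))$ and maps trivially to the second factor.

It follows that $\mathcal A$ is an abelian scheme over $T$. Moreover, the associated morphisms $\mathcal C_i\to\mathcal A^\vee$ contract all exceptional curves. By normality they descend to $\mathcal C_i^\flat$.

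Along a branch point section $(\lambda,y)=(e,0)$, the vector $\partial_y$ is Zariski tangent to every fibre of $\mathcal C_i^\flat$, including the singular ones. Differentiation therefore gives a map
$$\mathsf L^{2k_i+1}\longrightarrow\operatorname{Lie}\mathcal A^\vee .$$
It vanishes, because the Hodge bundle $(\operatorname{Lie}\mathcal A^\vee)^*$ is nef [G]. So on a general fibre, every form pulled back from $\mathcal A^\vee$ vanishes at all $2k_i+1$ finite branch points. Such a form is zero. This gives $b=0$, a contradiction. ∎

For $I\subseteq\{1,\dots,m\}$, let $b_I$ be the dimension of the projection of the very general $A(h)$ to the factors in $I$.

**Lemma 8.** *Let $S$ be a cone with $\dim S=b+1$, where $b=b(S)$. Let $k_i$ be the generic genus of $C_i$ on $S$.*

1. *There is a set $J=\bigsqcup J_i$, with $|J_i|=k_i$, partitioned into $b$ blocks. Each block meets each $J_i$ at most once, and $b_I$ is the number of blocks meeting $\bigcup_{i\in I}J_i$. In particular $b_{\{i\}}=k_i$.*
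2. *The $i$-th projection of $S$ has dimension $k_i+1$.*
3. *At a very general point of $S$, all multiple roots of the $R_i$ are double. The group $G$ in $(\ast)$ has dimension greater than $b$, unless every $R_i/\Gamma_i^2$ is squarefree.*

*Proof.* Choose $h_*\in S\setminus\{0\}$ with $b(h_*)=0$. By Lemma 6, its multiple roots are double, so the same holds generically on $S$.

Let $S'$ be the normalization of an irreducible germ at $h_*$ of the slice of $S$ with $x$ fixed. It has dimension $b$. Each double root at $h_*$ gives a local quadratic factor, with discriminant $c_j$. Let $J$ be the set of $j$ with $c_j\not\equiv0$ on $S'$. These functions vanish simultaneously only at the centre, by Lemma 6.

For loops in a sufficiently small Zariski-open subset of $S'$, consider the vectors of winding numbers of the $c_j$. Let $\mathcal M\subseteq\mathbb Q^J$ be their span. It contains a vector $\mu^0$ with no zero entry. A monomial in the $c_j$ with all winding numbers zero has no zeros or poles, so it is a unit.

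We claim that $\dim\mathcal M\ge b$. Choose irreducible germs $S'=S_0\supset\dots\supset S_b$ and indices $j_l$, such that $S_l$ is a component of the divisor of $c_{j_l}$ on $S_{l-1}$. At a general point of $S_l$, the function $c_{j_l}$ vanishes and the later ones do not. So no nontrivial monomial in $c_{j_1},\dots,c_{j_b}$ is a unit. This proves the claim.

Let $\beta_j$, $j\in J$, be the vanishing cycles. They form a complex basis of $\operatorname{Lie}\prod\operatorname{Jac}C_i$. At $h_*$ the dual forms are
$$\frac{\omega_j\,d\lambda}{2\pi\sqrt{-1}\,(\lambda-a_j)\sqrt{\lambda-e}}.$$
So the coordinates of $v$ tend to a fixed nonzero multiple of $\omega=(\omega_j)$.

By Picard–Lefschetz, the monodromy logarithm for winding vector $\mu$ is
$$\Lambda_\mu=\sum_j\mu_j\langle\,\cdot\,,\beta_j\rangle\beta_j.$$
These operators preserve $H_1(A,\mathbb Q)$ and its symplectic complement. The kernel and image of $\Lambda_{\mu^0}$ both equal $\bigoplus\mathbb Q\beta_j$. Hence
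$$\mathcal V:=\Lambda_{\mu^0}H_1(A,\mathbb Q)=H_1(A,\mathbb Q)\cap\bigoplus\mathbb Q\beta_j$$
has dimension $b$ and spans $\operatorname{Lie}A$. Passing to the limit gives $\omega\in\mathcal V\otimes\mathbb C$.

For $\mu\in\mathcal M$, the matrix $\operatorname{diag}(\mu_j/\mu^0_j)$ preserves $\mathcal V$. The algebra of all diagonal matrices preserving $\mathcal V$ is spanned by the projectors of a partition of $J$. There are thus at least $b$ blocks. Each supports a nonzero summand of $\mathcal V$, since every $\omega_j\neq0$.

So there are exactly $b$ blocks, and each summand is a rational line, spanned over $\mathbb C$ by the corresponding part of $\omega$. Lemma 6 now gives (1).

Within a block the winding numbers have fixed ratios, so the $c_j$ have the same zero set. One $c_j$ from each block therefore gives a finite surjective map $S'\to(\mathbb C^b,0)$. Thus the $i$-th projection of $S$ has dimension at least $k_i+1$. Lemma 7 gives equality, proving (2).

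For (3), suppose a nonempty set $J_0$ of nodes is left unnormalized. The cycles $\beta_j$, $j\in J\sqcup J_0$, form a basis of the Lie algebra of the product of generalized Jacobians. As above, all coordinates of $v$ are nonzero near $h_*$.

If $\dim G=b$, then $G\to A$ is an isogeny. So $\Lambda_{\mu^0}H_1(G,\mathbb Q)$ spans $\operatorname{Lie}G$. But it lies in the span of the $\beta_j$ with $j\in J$, which does not contain $v$. This is a contradiction. ∎

**Lemma 9.** *For $m=1$ and very general $h\in\mathcal B$, the Jacobian $\operatorname{Jac}C$ is simple.*

*Proof.* Consider the pencil $y^2=\lambda^\nu(\lambda^{2n+1-\nu}+\lambda+c)$. Each singular member has one node. The vanishing cycles lie over arcs that form a connected graph on the finite branch points. Two arcs with exactly one common endpoint give cycles with odd intersection number.

So the vanishing cycles span rational homology and have a connected intersection graph. A subspace invariant under powers of all the Picard–Lefschetz transformations is then zero or everything. ∎

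## 5. The limit of an invariant variety

Let $Z\subseteq M$ be irreducible and invariant, of dimension $d+1$. The closure of $\{(s,s\cdot z):s\neq0,\ z\in Z\}$ in $\mathbb C\times M$ is invariant. The solutions lying in it form an analytic set $\mathcal Z\subseteq X$.

The special fibre $\mathcal Z_0$ has pure dimension $d+1$. By Lemma 3, $h(\mathcal Z_0)$ is a finite union of cones. Let $S$ be one of its components, and let $h_0\in S$ be very general. Let $\Phi$ be the fibre over $h_0$, with the multiplicities of the divisor $s=0$. It is compact, of dimension
$$\ell=d+1-\dim S.$$

**Proposition 10.**

1. *Suppose a homogeneous polynomial of degree $\ell$ in the $\theta_i,\delta_i$ is represented on $X_1$ by a closed form whose restriction to $Z$ vanishes. Then it has degree zero on $\Phi$.*
2. *We have $d=2\ell=2b(S)$ and $\dim S=b(S)+1$. In particular $d$ is even.*
3. *On $\Phi$, the polynomials $U_i$, and in case (II) also $\tilde U_i$, vanish at all multiple roots of $R_i$.*
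4. *Each component of $\Phi$ is the image of a translate of $A(h_0)$ under a generically injective holomorphic map. The class $\delta_i$ pulls back to zero, and $\theta_i$ pulls back to a class coming from an ample class on $\operatorname{Jac}C_i$.*

*Proof.* (1) Choose a linear projection $\pi:\mathcal B\to\mathbb C^{\dim S}$ giving local coordinates on $S$ at $h_0$. Take a tube over a small ball about $h_0$. Let $\rho$ be a top-degree form of integral one, supported very near $\pi(h_0)$.

The form $(\pi\tilde h)^*\rho$ is closed. Its support meets $\mathcal Z_s$ compactly inside the tube, uniformly for small $s$. Let $\Xi$ be a smooth closed form on $X$ representing the given polynomial. Consider
$$\int_{\mathcal Z_s}(\pi\tilde h)^*\rho\wedge\Xi .$$
For $s\ne0$ this vanishes by Stokes' theorem, since scaling identifies $X_s$ with $X_1$. The integration currents $[\mathcal Z_s]$ are continuous in $s$ [Ki]. At $s=0$ the integral equals $\int_\Phi\Xi$.

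(2) If $2\ell>d$, every holomorphic $2\ell$-form annihilated by $D$ vanishes on $Z$. By Lemma 4 and part (1), this would give $\theta^\ell\cdot\Phi=0$, contradicting (4). So $2\ell\le d$. Together with Lemma 7 and $(\ast)$, this gives
$$\ell+1\le\dim S\le b(S)+1\le\ell+1 .$$

(3) Orbit closures in $\Phi$ have dimension at most $b(S)$. Apply Lemma 8(3) to the triples of the $U_i$, and also to those of the $\tilde U_i$.

(4) By part (3), the triples move on the ordinary Jacobians. In case (II), $w$ is a rational function of the triple along each orbit. Indeed, if $0$ is a simple root of $R$, then $w=-V(0)/U(0)$. If it is a double root, then $H(0)$ is constant and $w=(H(0)-V_\lambda(0))/U_\lambda(0)$. By (2) and coprimality of $(U,V,W)/\Gamma$, these denominators are not identically zero.

Each component of $\Phi$ is an orbit closure, by dimension. It is therefore birational to a translate of $A(h_0)$. The map from that translate extends holomorphically by equivariance, because every orbit meets its domain of definition. Its $i$-th component factors through $\operatorname{Jac}C_i$. There $\theta_i$ is effective with positive top self-intersection, hence ample.

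Finally, $\varphi_a^*\Delta_i-\Delta_i$ is the divisor of $\exp\int_0^aw_i$. So the pullback of $\mathcal O(\Delta_i)$ is invariant under a Zariski-dense group of translations. It therefore lies in $\operatorname{Pic}^0$. ∎

## 6. One equation

In this section $m=1$. Let $R=Q^2P$, where both $Q$ and $P$ are squarefree and $\deg P=2k+1$. For $\xi\in\mathbb C$, let $p_\xi=\xi\lambda^k+\cdots$ be the unique polynomial for which $p_\xi\,d\lambda/\sqrt P$ has purely imaginary periods. It is real-linear in $\xi$.

**Lemma 11.** *On the fibre of $X_0$ over such an $R$,*
$$c(\xi,\gamma)=Qp_\xi+O(1)$$
*uniformly in $\xi$ and $\gamma$. The polynomial $Qp_\xi$ depends continuously on $R$ in this class. If $k=1$, then for every $a\in\mathbb C$ some $p_\xi(a)$ is nonzero.*

*Proof.* By Lemma 3, we may move both endpoints by a bounded time into a fixed compact subset of $M$. It then suffices to estimate $\Pi=\int_0^\xi U\,d\xi$.

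Put $\chi=V/U$ and $y^2=R$. By (2), $\chi'=\lambda-u-\chi^2-R/U^2$. Differentiating in $\lambda$ gives
$$U=(V_\lambda-\chi U_\lambda)'+2y\,\partial_\lambda(y/U).\tag{6}$$

Let $a$ be a root of $Q$. If $U(a)\equiv0$, then $\Pi(a)=0$. Otherwise the last term of (6) vanishes at $a$, and $\chi(a)=\psi'/\psi$ for a solution of $\psi''=(a-u)\psi$. A further small move of the endpoints makes $\chi(a)$ uniformly bounded there. So $\Pi(a)=O(1)$. Hence $\Pi=Qp+O(1)$, with $p=\xi\lambda^k+\cdots$.

Fix a loop on $C$ avoiding the roots of $R$. The form $(V_\lambda-\chi U_\lambda)\,d\lambda/y$ has integer residues at those zeros of $U$ where $R\ne0$. So the real part of its period is a continuous function on the affine fibre. By (6), $\operatorname{Re}\oint\Pi\,d\lambda/y$ is the increment of this function, and is bounded. Thus $p=p_\xi+O(1)$.

For continuity, choose $N$ so large that $c(N\xi,\gamma)/N$ is uniformly close to $Qp_\xi$ on the given fibre. By properness this persists on nearby fibres. By additivity it persists for their long-time means.

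If $k=1$, then $p_1+\sqrt{-1}\,p_{\sqrt{-1}}$ is constant. If it were zero, $p_1\,d\lambda/\sqrt P$ would have no periods. Its primitive would be an elliptic function with one simple pole, which is impossible. ∎

The next lemma is a connectedness argument in the style of Ważewski.

**Lemma 12.** *Let $h_0\in h(\mathcal Z_0)$ have $Q$ squarefree. Let $\sigma$ be holomorphic near $h_0$, with $\sigma(h_0)=0$, and not identically zero on the germ of $h(\mathcal Z_0)$. Suppose that $d\sigma_{h_0}(Qp_\xi)\ne0$ for some $\xi$. Then $\sigma\circ h$ has no continuous square root on the part of $\mathcal Z_0$ over a neighbourhood of $h_0$.*

*Proof.* Multiply $\sigma$ by a constant so that $c_0\,d\sigma(Qp_\xi)>0$. Suppose that $\eta$ is a continuous square root, and put $\tilde\sigma=\sigma\circ\tilde h$.

Replace $\xi$ by a large multiple. Lemma 11 then gives, on a small tube and for $s>0$,
$$\operatorname{Re}\tilde\sigma(\varphi_\xi\gamma)\ge\operatorname{Re}\tilde\sigma(\gamma)+\varepsilon .\tag{7}$$
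During one step $\tilde h$ moves by $O(\varepsilon)$. So there is $T>0$ such that orbits starting sufficiently near the fibre remain in the tube for $\lfloor T/\varepsilon\rfloor$ steps. Extend $\eta$ continuously to the tube. Then $\eta^2-\tilde\sigma\to0$ uniformly on $\mathcal Z_s$ as $s\to0$.

In the normalization of $\mathcal Z$, take an irreducible germ of the divisor $s=0$ over $h_0$ on which $\sigma$ is nonconstant. On this germ $\eta$ takes all small values. Choose two general points of it with $\operatorname{Re}\sigma>0$ and opposite signs of $\operatorname{Re}\eta$. Join them by a path of general points on which $|\sigma|<T/4$.

Along this path the normalization is smooth, and $s$ is locally a power of a coordinate. So the path deforms into $\mathcal Z_s$ for small $s>0$.

Flow the deformed path for $\lfloor T/\varepsilon\rfloor$ steps. By (7), $\operatorname{Re}\tilde\sigma$ has a positive lower bound, independent of $s$, on the final path and on the trajectories of both endpoints. So $\operatorname{Re}\eta$ never vanishes on this connected set. But it has opposite signs at the two original endpoints, a contradiction. ∎

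**Theorem 13.** *For $m=1$, the irreducible invariant subvarieties are $M$ and the curves defined by rational solutions.*

*Proof.* Write $d=2k$. If $k=n$, then $Z=M$. If $k=0$, the solution is algebraic and meromorphic, hence rational. Suppose $0<k<n$.

By Proposition 10 and Lemma 8, each component $S$ of $h(\mathcal Z_0)$ has dimension $k+1$ and generic genus $k$. By Lemma 5, it is the whole image of $\Sigma(N,k)$, for one of the forms (5).

*Case 1: some component has $k<\lfloor N/2\rfloor$.*

We first find a suitable cuspidal curve in $S$. The resultant of $Q$ and $P$ is homogeneous of positive degree. So it vanishes at some point $(Q_1,P_1)$ of the surface $\Sigma(N,1)$ other than the vertex. By Lemma 5, $Q_1^2P_1$ has one triple root $a$, its other roots are at most double, and none is zero. By Lemma 11, the corresponding $R$ satisfies
$$\partial_\lambda(Qp_\xi)(a)\ne0\quad\text{for some }\xi.\tag{8}$$

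Move $k-1$ double factors other than $(\lambda-a)^2$ from $Q_1^2$ into $P_1$. This gives a point on the resultant divisor of $\Sigma(N,k)$. That divisor has dimension $k$, since the resultant is nonzero at genus zero points. At a general nearby point of it, $P$ is squarefree. Indeed, the exceptions come from the resultant divisor of $\Sigma(N,k-1)$, of dimension $k-1$.

We obtain $h_0\in S$ of genus $k$, with one triple root $a\ne0$ and otherwise at most double roots. By continuity, it satisfies (8).

Near $h_0$, let $\lambda^3+e_1\lambda^2+e_2\lambda+e_3$ be the factor of $R$ with roots near $a$. Put $\sigma=e_1^2-3e_2$. On variations $\dot R$ with $\dot R(a)=0$, the differential $d\sigma$ is a nonzero multiple of $\dot R_\lambda(a)$. So $d\sigma(Qp_\xi)\neq0$.

All points of $h(\mathcal Z_0)$ have genus at most $k$. Near $h_0$, their cubic factor therefore has the form $(\lambda-a_1)^2(\lambda-a_2)$, with $a_1\ne a_2$ generically. Then $a_1-a_2$ is a continuous square root of $\sigma$. This contradicts Lemma 12.

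*Case 2: no such component exists.*

Then we are in case (II), $k=n-1$, and $h(\mathcal Z_0)$ is the hyperplane $\{R=\lambda^2f\}$. Put $\sigma=h_\lambda(0)$, which equals $f(0)$ on this hyperplane.

Choose a point of $\Sigma(2n-1,1)$, other than the vertex, with $P(0)=0$. By Lemmas 5 and 11, it satisfies (8) with $a=0$. So does a general nearby point $h_0$ of the hyperplane with $\sigma(h_0)=0$. Thus $d\sigma(Qp_\xi)\ne0$ at $h_0$.

By Proposition 10(3), $U(0)=\tilde U(0)=0$ on all components of $\mathcal Z_0$ dominating the hyperplane. Since $h_0$ is general in $\{\sigma=0\}$, any other component lies over $\{\sigma=0\}$ near $h_0$.

Where $\sigma\ne0$, the function $H(0)$ is therefore constant along orbits, and $H(0)^2=\sigma$ by (3). Extending it by zero over $\{\sigma=0\}$ gives a continuous square root. This again contradicts Lemma 12. ∎

## 7. Several equations

For $I\subseteq\{1,\dots,m\}$, let $Z_I$ be the closure of the corresponding projection of $Z$. Write $\dim Z_I=d_I+1$.

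**Proposition 14.** *Suppose that $Z$ dominates each $M_i$. Then $\{1,\dots,m\}$ is partitioned into classes such that $d$ is $2n$ times the number of classes, and $d_{\{i,i'\}}=2n$ whenever $i,i'$ lie in one class.*

*Proof.* We first consider an arbitrary irreducible invariant $Z$. It has no nonconstant rational first integral, since a level set would be invariant with odd $d$.

For $p=(p_1,\dots,p_m)$ with $\sum p_i=d/2$, put $\Omega^p=\bigwedge\Omega_i^{p_i}|_Z$. These are invariant $d$-forms annihilated by $D$, so their ratios are first integrals, hence constants. By Lemma 4 and Proposition 10, every linear relation among them holds among the numbers $\theta^p\cdot\Phi$. These numbers are not all zero, by (4). Hence
$$\Omega^p=(\theta^p\cdot\Phi)\,\Upsilon\quad\text{for all }p,\tag{9}$$
for one nonzero form $\Upsilon$. In particular, a general constant combination of the $\Omega_i$ is generically nondegenerate on $TZ/\mathbb CD$.

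We claim that a general combination of the $\Omega_i$, $i\notin I$, is nondegenerate on the general fibre of $Z\to Z_I$. Suppose not. Take a component of the $N$-fold fibre product of $Z$ over $Z_I$ that dominates each copy. It is invariant, so some combination of its forms is symplectic modulo $D$. The relative tangent space has codimension $d_I$ in this symplectic space, and a radical of dimension at least $N$. This is impossible for $N>d_I$.

Combining the claim with nondegeneracy on $Z_I$, we get
$$\max\Big\{\sum_{i\in I}p_i:\ \Omega^p\ne0\Big\}=d_I/2.$$
By (9) and Proposition 10(4), the same maximum is $b_I$. So $d_I=2b_I$.

Now suppose that $Z$ dominates each factor. Then $k_i=b_{\{i\}}=n$. By Lemma 8(2), $S$ dominates each single-factor base. By Lemma 9, each $\operatorname{Jac}C_i$ is simple. So $b_{\{i,i'\}}$ is $n$ or $2n$.

Thus the sets of blocks meeting $J_i$ and $J_{i'}$ are equal or disjoint. Equality defines the required partition. ∎

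Order $\mathbb C$ lexicographically, first by real part and then by imaginary part, and write $\prec$ for this order. Bäcklund transformations take any admissible $\alpha$ to a value with
$$0\preceq\alpha\prec\tfrac12.\tag{10}$$
For such $\alpha$, and also in case (I), *every residue in Lemma 2 is $\succ0$*.

**Proposition 15.** *Let $m=2$ and $d=2n$, and suppose that $Z$ dominates both factors. In case (II), assume (10) for both parameters. Then the two equations coincide. On $Z$ we have $w_2=w_1$, or else $w_2=-w_1$ in case (II) with $\alpha=0$.*

*Proof.* *Step 1: both projections are birational.* Normalize $M_1$ in the function field of $Z$, and suppose this cover ramifies over a hypersurface. There are no invariant hypersurfaces, so $D$ is generically transverse to it.

Take flow-box coordinates at a general ramification point. Along each orbit, $w_2$ and its derivatives are single-valued functions of $x$, by meromorphy. So the local monodromy fixes the whole function field of $Z$, a contradiction.

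By purity of the branch locus, the cover is étale. It is trivial because $M_1$ is an affine space. The same applies to $M_2$.

By Lemma 8 and Proposition 10, a component of $\mathcal Z_0$ over $S$ dominates both factors. Order of vanishing along a divisor above it shows that the weighted degree functions on $\mathbb C(M_1)=\mathbb C(M_2)$ coincide. Denote them by $\deg$.

*Step 2: $\Omega_2=c\,\Omega_1$ with $c>0$.* View $\Omega_2$ as a rational form on $M_1$. Its polar divisor is invariant, so it is polynomial. Modulo $dx$ it has weight at most $\kappa$, by Step 1.

Let $Y=\partial/\partial w_1^{(2n-1)}$. For weight reasons, both $\iota_Y\Omega_1$ and $\iota_Y\Omega_2$ are constant multiples of $dw_1$ modulo $dx$. So some nontrivial constant combination of $\Omega_1,\Omega_2$ annihilates $Y$ as well as $D$.

The kernel of this combination is stable under bracketing with $D$. The iterated brackets of $Y$ with $D$, together with $D$, span the tangent space. So the combination vanishes. By (9) and ampleness, $\Omega_2=c\,\Omega_1$ with
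$$c=\frac{\theta_1^{n-1}\theta_2\cdot\Phi}{\theta_1^n\cdot\Phi}>0 .$$

*Step 3: $w_2$ is a polynomial on $M_1$.* The rational form $\vartheta_2-c\vartheta_1$ is closed. On the two affine spaces $M_1$ and $M_2$ we can therefore write it as
$$\sum_j\rho_j\,d\log G_j+dg\qquad\text{and}\qquad-c\sum_j\hat\rho_j\,d\log\hat G_j+d\hat g .$$
Here $g,\hat g$ are rational. The $G_j$ are the irreducible polynomials on $M_1$ along which $w_2$ has poles. The $\hat G_j$ are those on $M_2$ along which $w_1$ has poles.

The coefficients can be computed along transverse orbits, so they are the residues in Lemma 2. All of them are $\succ0$. Comparing residues along the divisorial valuation $-\deg$ gives
$$\sum_j\rho_j\deg G_j+c\sum_j\hat\rho_j\deg\hat G_j=0 .$$
Both sums must therefore be empty.

*Step 4: identification.* The polynomial $w_2$ has the same weighted degree as $w_1$, so $w_2=aw_1+a_0$ for constants $a\neq0$ and $a_0$. Write the equations as $E_i[w]=0$, monic in $w^{(2n)}$. Then $E_2[aw+a_0]=aE_1[w]$ identically.

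In case (I), the coefficient of $x$ gives $a=1$. Taking $w$ constant and using $t_n=0$ gives $a_0=0$ and equality of the $t_j$.

In case (II), the coefficient of $x$ gives $a_0=0$, and that of $w^{2n+1}$ gives $a^{2n}=1$. Contracting $\Omega_2=c\,\Omega_1$ with $Y$ gives $a^2=c>0$. So $a=\pm1$. Taking $w$ constant now shows that the $t_j$ agree and $\alpha_2=a\alpha_1$. By (10), $a=-1$ forces $\alpha_1=\alpha_2=0$. ∎

## 8. Proofs of the main theorems

The algebraic relations over $\mathbb C$ among $x$ and the derivatives of a tuple of solutions define an irreducible invariant subvariety. Theorem 13 and Proposition 14 therefore give the following statement.

> $(\ast\ast)$ Finitely many solutions of an admissible equation of order $2n$ generate a differential field whose transcendence degree over $\mathbb C(x)$ is a multiple of $2n$.

**Proof of Theorem A.** We may assume $K$ algebraically closed. Let $Y$ be the locus of $(w,\dots,w^{(2n-1)})$ over $K$, and let $e=\dim Y$.

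The tensor powers of $K(Y)$ over $K$ are differential domains. They provide solutions whose jets $z_1,z_2,\dots$ are independent generic points of $Y$. These points are Zariski dense in $Y$ over the field they generate with $K$. So $Y$ is defined over $K_N=\mathbb C(x)(z_1,\dots,z_N)$ for some $N$.

Then $z_{N+1}$ has transcendence degree exactly $e$ over $K_N$. By $(\ast\ast)$, $2n$ divides $e$. Since $e\le2n$, the theorem follows. ∎

**Proof of Theorem B.** Pass to a minimal dependent subfamily. It has at least two members, by Theorem 13. By Theorem A, each member is algebraic over the differential field generated by the others. So the total transcendence degree equals $\sum_j2n_j-2n_i$ for every $i$. Hence all the $n_i$ are equal.

By Proposition 14, the subfamily is a pair, with transcendence degree $2n$. In case (II), apply classical Bäcklund transformations to arrange (10). They do not change the differential fields generated. Proposition 15 completes the proof. ∎

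## References

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[CG] O. Christov, G. Georgiev, Non-integrability of some higher-order Painlevé equations in the sense of Liouville, arXiv:1412.2867.

[CJP] P. Clarkson, N. Joshi, A. Pickering, Bäcklund transformations for the second Painlevé hierarchy: a modified truncation approach, *Inverse Problems* 15 (1999).

[DSS] A. Domrin, M. Shumkin, B. Suleimanov, Meromorphy of solutions for a wide class of ordinary differential equations of Painlevé type, arXiv:2110.09858. See also their paper in *Trudy Mat. Inst. Steklova* 311 (2020), 106–122.

[EN] C. Eagles, J. Nagloo, On transformations in the second Painlevé family, arXiv:2611.17179.

[FN] J. Freitag, J. Nagloo, Algebraic relations between solutions of Painlevé equations, arXiv:1710.03304.

[G] P. Griffiths, Periods of integrals on algebraic manifolds III, *Publ. Math. IHÉS* 38 (1970).

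[GK] S. Grushevsky, I. Krichever, The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces, *Surveys in Differential Geometry* 14 (2009).

[IP] A. Its, A. Prokhorov, On some Hamiltonian properties of the isomonodromic tau functions, *Rev. Math. Phys.* 30 (2018).

[IVY] R. Inoue, P. Vanhaecke, T. Yamazaki, Singular fiber of the Mumford system and rational solutions to the KdV hierarchy, arXiv:0806.2362.

[JM] N. Joshi, M. Mazzocco, Existence and uniqueness of tri-tronquée solutions of the second Painlevé hierarchy, *Nonlinearity* 16 (2003), 427–439.

[Ki] J. King, The currents defined by analytic varieties, *Acta Math.* 127 (1971).

[Ku] N. Kudryashov, Nonlinear fourth-order differential equations with solutions in the form of transcendents, *Teoret. Mat. Fiz.* 122 (2000).

[Na] J. Nagloo, Geometric triviality of the strongly minimal second Painlevé equations, arXiv:1302.4338.

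[Ni1] K. Nishioka, A note on the transcendency of Painlevé's first transcendent, *Nagoya Math. J.* 109 (1988).

[Ni2] K. Nishioka, Algebraic independence of Painlevé first transcendents, *Funkcial. Ekvac.* 47 (2004).

[NO] M. Noumi, K. Okamoto, Irreducibility of the second and the fourth Painlevé equations, *Funkcial. Ekvac.* 40 (1997).

[NP1] J. Nagloo, A. Pillay, On algebraic relations between solutions of a generic Painlevé equation, arXiv:1112.2916.

[NP2] J. Nagloo, A. Pillay, On the algebraic independence of generic Painlevé transcendents, arXiv:1209.1562.

[Sh] S. Shimomura, Poles and α-points of meromorphic solutions of the first Painlevé hierarchy, *Publ. RIMS* 40 (2004).

[Si] Y. Sibuya, *Linear Differential Equations in the Complex Domain: Problems of Analytic Continuation*, AMS, 1990.

[U] H. Umemura, Second proof of the irreducibility of the first differential equation of Painlevé, *Nagoya Math. J.* 117 (1990).

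[UW] H. Umemura, H. Watanabe, Solutions of the second and fourth Painlevé equations I, *Nagoya Math. J.* 148 (1997).
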